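# Number fields of bounded root discriminant in polynomial time, and explicit universal wiretap codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the rings of integers of an infinite tower of number fields of bounded root discriminant, in time polynomial in the degree. No unproved hypothesis is used. This solves a problem raised by Peikert and Rosen and by Luzzi, Vehkalahti and Ling. The best previous efficient construction had root discriminant $O(n^\varepsilon)$ in degree $n$. Our fields can be totally real and Galois with prescribed split primes, or totally complex with root discriminant below 157. A variant is specified in time polynomial in $\log n$. By a separate argument we also settle the question of Luzzi, Vehkalahti and Ling on universal MIMO wiretap codes with no gap to capacity.

## 1. Introduction

### 1.1 Number fields

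The root discriminant of a number field $K$ of degree $n$ is $\operatorname{rd}(K)=|\Delta_K|^{1/n}$. Golod and Shafarevich [GS] proved that it can stay bounded as $n\to\infty$. For totally complex towers, Martinet [Mar] obtained the bound 92.37, and Hajir, Maire and Ramakrishna [HMR] obtained 78.43. No infinite family can stay below 22.3, or below 44.7 under GRH [Od].

These fields underlie the codes of Lenstra [Le1] and Guruswami [Gu], the worst-case to average-case lattice reduction with factor $O(\sqrt{\log n})$ of Peikert and Rosen [PR], and the almost universal wiretap codes of Luzzi, Vehkalahti and Ling [LVL]. The existence proofs do not give an efficient algorithm. Peikert and Rosen asked for one, and [LVL, §VIII] names its absence as the reason those codes are not explicit. The best previous result I know is due to Bleher and Chinburg [BC]: for each $\varepsilon>0$, an efficient construction with $\operatorname{rd}(K)=O(n^\varepsilon)$.

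To *compute* $K$ means to output the multiplication table of a $\mathbb Z$-basis of $\mathcal O_K$. Write $\|x\|_\infty$ for the largest absolute value of a conjugate of $x$. Call a tower $K_0\subset K_1\subset\cdots$ of quadratic extensions *explicit* if a deterministic algorithm does the following in time polynomial in $n=[K_j:\mathbb Q]$:

- it computes $K_j$;
- it finds $n$ linearly independent elements of $\mathcal O_{K_j}$ with $\|x\|_\infty=O(1)$, and a $\mathbb Z$-basis with $\|x\|_\infty=O(n)$.

**Theorem 1.** Let $T$ be a finite set of primes. There is an explicit tower $\mathbb Q=K_0\subset K_1\subset\cdots$ of totally real, tamely ramified Galois extensions of $\mathbb Q$ in which every prime of $T$ splits completely. From some level on the tower is unramified, so its root discriminant is eventually constant.

**Theorem 2.** There is an explicit tower of totally complex fields with root discriminant less than 157.

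More generally, suppose a totally complex number field has an infinite Galois pro-2 extension, ramified only at finitely many odd primes, whose finite subextensions have root discriminant at most $D$. Then for every $\varepsilon>0$ there is an explicit totally complex tower with root discriminant at most $(2+\varepsilon)D$.

If only generators are wanted, the running time can be exponentially smaller.

**Theorem 3.** There are an absolute constant $C$ and a deterministic algorithm that, given a large integer $n$, computes in time $(\log n)^{O(1)}$ a number field $F$ and elements $\gamma_1,\dots,\gamma_r\in\mathcal O_F$ with the following property. The field $F(\sqrt[3]{\gamma_1},\dots,\sqrt[3]{\gamma_r})$ has degree in $[n,3n)$, and both it and its normal closure have root discriminant at most $C$.

The idea resembles code concatenation. A Golod–Shafarevich tower can be climbed to degree $d$ by exhaustive search in time $2^{O(d)}$. At that level there are $2^{\Omega(d)}$ quadratic extensions with conductor dividing one fixed ideal, and the same search finds them all. Their compositum has degree $2^{\Omega(d)}$ and bounded root discriminant. The search therefore takes time polynomial in the degree of its output.

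Linear growth of class group ranks in towers was studied by Hajir [Ha]. Bleher and Chinburg also use elementary abelian layers. Couveignes and Gasnier [CG] use large abelian covers of curves to obtain fast algebraic geometry codes.

Our algorithm builds its own tower. It does not compute the Hilbert class field of an arbitrary field, or decode the resulting lattices. Its exponent depends on $T$ or $\varepsilon$ and has not been optimized.

### 1.2 Wiretap codes

Theorems 1 and 2 make the lattices of [LVL] constructible in polynomial time (Section 5). Those codes still have a constant gap to capacity. The "ultimate goal" stated in [LVL, §I] is one code achieving $C_b-C_e$ uniformly over all channel pairs in which Bob's capacity is at least $C_b$ and Eve's is at most $C_e$. Its achievability was left open.

Alice has $t$ antennas and $N$ channel uses. Using private randomness, she sends $x\in\mathbb C^{tN}$, with $\mathbb E\|x\|^2\le tN$ for each message. Bob receives $Hx+w$ and Eve receives $Gx+w'$, where the noise is standard complex Gaussian. The matrices do not depend on $x$. Bob knows $H$, Eve knows both, and Alice knows neither. There is no shared randomness.

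The *error* is the maximum error probability over messages. The *leakage* is the maximum total variation distance between Eve's views of two messages. Vanishing leakage is semantic security [BTV]. Rates are in nats. Summing over the singular values $\sigma$ of $H$, put
$$I(H)=\sum\ln(1+\sigma^2),\qquad I_\Gamma(H)=\sum\ln\bigl(1+\min(\sigma^2,\Gamma)\bigr).$$

**Theorem 4.** Fix $t\ge1$, $C_e\ge0$ and $0<R<C_b-C_e$. There is $c>0$ such that the following hold for large $N$.

(a) Some code of rate at least $R$ has error and leakage at most $e^{-cN}$ for all matrices with $I(H)\ge NC_b$ and $I(G)\le NC_e$.

(b) Let $N$ be a power of 4. There is a code of rate at least $R$, with polynomial-time construction, encoding and decoding, whose error and leakage are at most $e^{-N^c}$ for all
$$H=\operatorname{diag}(H_1,\dots,H_N),\qquad G=\operatorname{diag}(G_1,\dots,G_N)$$
with $I_{\ln N}(H)\ge NC_b$ and $I(G)\le NC_e$. Each block has $t$ columns, and decoding time counts arithmetic operations on Bob's data.

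No rate above $C_b-C_e$ is possible, even for scalar matrices [LH]. Part (a) contains the arbitrarily varying model of [LVL]. In (b), Bob's gains are credited only up to $\ln N$. By monotone convergence and the ergodic theorem, this costs nothing for any fixed stationary ergodic fading process of finite capacity.

For static channels, the rate $C_b-C_e$ was known nonconstructively [SL], and lattice codes were known with a gap of $t$ nats [CLB]. He and Yener [HY] treated a varying eavesdropper with a known main channel. He and Luo [HL] treated discrete arbitrarily varying channels. Chou [Ch] gave efficient codes under channel uncertainty, and left open both an arbitrarily varying main channel and semantic security.

## 2. Finding all small quadratic extensions

For a field $L$ of degree $d$, put $\|x\|_2^2=\sum_\sigma|\sigma x|^2$, summing over all $d$ complex embeddings. The lattice $\mathcal O_L\subset L\otimes\mathbb R$ has covolume $|\Delta_L|^{1/2}$. By the arithmetic–geometric mean inequality, its nonzero vectors have length at least $\sqrt d$. For an extension $E/L$ with relative discriminant $\mathfrak d_{E/L}$,
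$$\operatorname{rd}(E)=\operatorname{rd}(L)\,\mathrm N(\mathfrak d_{E/L})^{1/[E:\mathbb Q]}.\tag{1}$$
In particular, passing to a subfield does not increase the root discriminant.

We use the following deterministic, unconditional algorithms.

**(A1)** In polynomial time one can factor polynomials over a number field, and hence extract square roots and test normality. One can also find primitive elements, approximate the complex embeddings, and do ideal arithmetic in a given ring of integers. A prime $p$ can be decomposed in time polynomial in $p$ and the input size. See [Le2].

**(A2)** Given an order and a list of primes containing those that divide its index in the maximal order, one can compute the maximal order in polynomial time [BL].

**(A3)** The points of a rank $d$ lattice in an ellipsoid can be listed in time $2^{O(d)}g$, times a polynomial in the input size. Here $g$ is the largest number of lattice points in a translate of the ellipsoid [MV, DPV].

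In lattice algorithms we replace $\|\cdot\|_2$ by a Euclidean norm with rational Gram matrix that is within a factor 2 of it.

**Sizes.** Whenever we compute a field, we LLL-reduce its integral basis $b_1,\dots,b_d$. Then $\prod\|b_i\|_2\le2^{O(d^2)}|\Delta_L|^{1/2}$. Every factor is at least 1, so each obeys the same bound. By Cramer's rule, the coordinates of any $x$ are at most $2^{O(d^2)}\|x\|_2$. A field of bounded root discriminant thus gets a multiplication table of $d^{O(1)}$ bits, however it was obtained. Sizes therefore do not accumulate along a tower.

**Short integers.** Fix $B$, and suppose $\operatorname{rd}(L)$ is bounded. In time $2^{O(d)}$ we can list a set of nonzero integers of $L$ that contains all those with $\|x\|_\infty\le B$ and none with $\|x\|_\infty>2B$. Indeed, points of $\mathcal O_L$ are at least $\sqrt d$ apart, so any ball of radius $O(\sqrt d)$ contains $2^{O(d)}$ of them. Apply (A3) and filter numerically. The listed elements have norm at most $(2B)^d$ in absolute value, so trial division factors these norms in time $2^{O(d)}$.

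**Lemma 5.** Let $L$ have degree $d$.

(i) $\mathcal O_L$ contains $d$ linearly independent elements with $\|x\|_\infty\le\operatorname{rd}(L)$.

(ii) Every quadratic extension $E/L$ equals $L(\sqrt\alpha)$ for some $\alpha\in\mathcal O_L$ with
$$\|\alpha\|_\infty\le\operatorname{rd}(L)\,\mathrm N(\mathfrak d_{E/L})^{1/d}.$$

*Proof.* (i) We use the multiplication argument of [B+]. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima for $\|\cdot\|_\infty$, attained at independent vectors $v_1,\dots,v_d$. The unit ball has volume at least $2^d$, so Minkowski's second theorem gives $\prod\lambda_i\le|\Delta_L|^{1/2}$.

For each $i$, the products $v_av_b$ with $a\le i$ and $b\le d+1-i$ span $L$. Otherwise a nonzero linear form $f$ would vanish on them. The nondegenerate pairing $f(xy)$ would then have orthogonal subspaces whose dimensions sum to $d+1$. Hence $\lambda_d\le\lambda_i\lambda_{d+1-i}$. Multiplying over $i$ gives $\lambda_d^d\le|\Delta_L|$.

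(ii) The nontrivial automorphism of $E/L$ splits $E\otimes\mathbb R$ into orthogonal eigenspaces $V^+$ and $V^-$ of dimension $d$. The space $V^+$ is $L\otimes\mathbb R$ with lengths multiplied by $\sqrt2$. The projection onto $V^+$ is half the trace, so it maps $\mathcal O_E$ into $\frac12\mathcal O_L$. The image has covolume at least $2^{-d/2}|\Delta_L|^{1/2}$. Therefore $\mathcal O_E\cap V^-$ has covolume at most $2^{d/2}|\Delta_E/\Delta_L|^{1/2}$.

The unit ball of $\|\cdot\|_\infty$ in $V^-$ is a product. Each real place of $L$ contributes a segment of length $2\sqrt2$, and each complex place a disc of radius 2. Its volume is at least $2^{3d/2}$. By Minkowski's theorem there is a nonzero $x\in\mathcal O_E\cap V^-$ with $\|x\|_\infty^d\le|\Delta_E/\Delta_L|^{1/2}$. Take $\alpha=x^2$ and use $|\Delta_E|=|\Delta_L|^2\,\mathrm N(\mathfrak d_{E/L})$. ∎

**Proposition 6.** Fix $B$. Given $L$ of degree $d$ with $\operatorname{rd}(L)\le B$, one can compute in time $2^{O(d)}$ all quadratic extensions $E/L$ with $\mathrm N(\mathfrak d_{E/L})\le B^d$. Each is given as $L(\sqrt\alpha)$ with $\alpha\in\mathcal O_L$ and $\|\alpha\|_\infty\le2B^2$.

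*Proof.* List the short integers for the bound $B^2$ and discard the squares. By Lemma 5(ii), every required extension occurs. The order $\mathcal O_L[\sqrt\alpha]$ has relative discriminant $(4\alpha)$, so its index involves only primes dividing $2\mathrm N(\alpha)$. These primes are known, and (A2) gives $\mathcal O_E$. Discard duplicates and extensions whose discriminant is too large. ∎

## 3. From exponential time to polynomial time

Let $T$ be a finite set of rational primes, and let $\mathfrak m$ be a nonzero ideal of $\mathcal O_L$ prime to $T$. Let $s(L)$ be the number of places of $L$ that are archimedean or lie above $T$. Call a quadratic extension $E/L$ *admissible* if $\mathfrak d_{E/L}\mid\mathfrak m$ and all these places split in $E$. Let $A(L)$ be the compositum of the admissible extensions. For a finite abelian group $X$, write $\operatorname{rk}_2X=\dim_{\mathbb F_2}X/X^2$.

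**Lemma 7.** Every quadratic subextension of $A(L)/L$ is admissible. Moreover,
$$\log_2[A(L):L]\ge\operatorname{rk}_2(\mathcal O_L/\mathfrak m)^\times-s(L),\qquad \operatorname{rd}(A(L))\le\operatorname{rd}(L)\,\mathrm N(\mathfrak m)^{1/d}.$$

*Proof.* Let $\mathcal C$ be the ray class group modulo $\mathfrak m$, with no real places in the modulus, divided by the classes of the primes above $T$. The finite conductor of a quadratic extension is its discriminant. By class field theory, admissible extensions correspond to characters of $\mathcal C$ of order 2. This proves the first claim and gives $\operatorname{Gal}(A(L)/L)\cong\mathcal C/\mathcal C^2$.

There is an exact sequence
$$U_T\longrightarrow(\mathcal O_L/\mathfrak m)^\times\longrightarrow\mathcal C,$$
where $U_T$ is the group of elements that are units away from $T$. By Dirichlet's theorem, $U_T$ is generated by $s(L)$ elements. So $\mathcal C$ has a subgroup of 2-rank at least $\operatorname{rk}_2(\mathcal O_L/\mathfrak m)^\times-s(L)$, which gives the degree bound.

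By the conductor–discriminant formula, $\mathfrak d_{A(L)/L}$ divides $\mathfrak m^{[A(L):L]}$. Now apply (1). ∎

A *base tower* is a tower $L_0\subset L_1\subset\cdots$ of quadratic extensions with bounded root discriminant and the following property. We have $L_{i+1}=L_i(\sqrt{\beta_i})$ with $\beta_i\in\mathcal O_{L_i}$ and $\|\beta_i\|_\infty=O(1)$, and both $L_i$ and $\beta_i$ can be computed in time $2^{O(d_i)}$, where $d_i=[L_i:\mathbb Q]$.

**Proposition 8.** Fix a base tower, a set $T$, and an ideal $\mathfrak m$ of $\mathcal O_{L_0}$ prime to $T$. Define $A_i=A(L_i)$ using $\mathfrak m\mathcal O_{L_i}$. Suppose that for some $c>0$ and all $i$,
$$\operatorname{rk}_2(\mathcal O_{L_i}/\mathfrak m\mathcal O_{L_i})^\times-s(L_i)\ge c\,d_i.\tag{2}$$
Then there is an explicit tower starting at $L_0$, each member of which lies in some $A_i$. Its root discriminants are at most $\mathrm N(\mathfrak m)^{1/d_0}\sup_i\operatorname{rd}(L_i)$.

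If all $L_i$ are Galois 2-extensions of $\mathbb Q$ and $\mathfrak m$ is generated by a rational integer, its members can be taken Galois over $\mathbb Q$.

*Proof.* Splitting is preserved under base change, and the new relative discriminant divides the extension of the old one. So if $E/L_i$ is admissible, then $EL_{i+1}/L_{i+1}$ is trivial or admissible. Hence
$$L_0\subseteq A_0\subseteq A_0L_1\subseteq A_1\subseteq A_1L_2\subseteq A_2\subseteq\cdots.$$
We refine this chain into quadratic steps. Lemma 7 then gives the discriminant bound.

*Algorithm.* Start in stage 0 with $M=L_0$. During stage $i$ we have $L_i\subseteq M\subseteq A_i$.

1. On entering stage $i$, use Proposition 6 and (A1) to list the admissible extensions $E=L_i(\sqrt{\alpha_E})$.
2. While some $\alpha_E$ is not a square in $M$, adjoin the square root of the first such element to $M$.
3. Now $M=A_i$. Replace $M$ by $M(\sqrt{\beta_i})$, which may equal $M$, and enter stage $i+1$.

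Stop as soon as $M$ has the requested degree $n$.

In the Galois case, step 2 takes the first $\alpha_E$ that gives a proper extension normal over $\mathbb Q$. One exists whenever $M\ne A_i$. Indeed, $A_i/\mathbb Q$ is a Galois 2-extension, and a nontrivial normal subgroup of a finite 2-group has a subgroup of index 2 that is normal in the whole group. This gives a quadratic extension of $M$ inside $A_i$ that is normal over $\mathbb Q$. It has the form $M(\sqrt{\alpha_E})$ because $A_i/L_i$ is multiquadratic.

*Running time.* If stage $i\ge1$ is entered, Lemma 7 and (2) give
$$n\ge[A_{i-1}:L_{i-1}]\ge2^{c\,d_i/2}.$$
Thus $d_i=O(\log n)$ in every stage. Computing $L_i$, listing its admissible extensions, and factoring the integers $\mathrm N_{L_i/\mathbb Q}(\alpha_E)$ and $\mathrm N_{L_i/\mathbb Q}(\beta_i)$ therefore take time $2^{O(d_i)}=n^{O(1)}$.

There are at most $\log_2n$ proper adjunctions, each preceded by $n^{O(1)}$ tests from (A1). When we adjoin $\sqrt\alpha$, the index of $\mathcal O_M[\sqrt\alpha]$ involves only primes dividing $2\mathrm N_{L_i/\mathbb Q}(\alpha)$, so (A2) gives the new ring of integers. Every $M$ has bounded root discriminant, so its reduced table has $n^{O(1)}$ bits. The total time is $n^{O(1)}$.

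*Short vectors.* If $L_i\subseteq M\subseteq A_i$, then
$$M=L_i\oplus\bigoplus_{E\subseteq M}L_i\sqrt{\alpha_E}.$$
By Lemma 5(i), listing short integers yields $d_i$ independent elements $\omega\in\mathcal O_{L_i}$ with $\|\omega\|_\infty=O(1)$. The elements $\omega$ and $\omega\sqrt{\alpha_E}$ form $n$ independent integers $v_1,\dots,v_n$ with $\|v_j\|_\infty=O(1)$. The Hermite normal form of $\mathcal O_M$ with respect to the $v_j$ is a $\mathbb Z$-basis whose coordinates lie in $[0,1]$. Its elements have $\|\cdot\|_\infty=O(n)$. ∎

## 4. Proofs of Theorems 1–3

### Proof of Theorem 1

We use the Golod–Shafarevich criterion with splitting conditions [GS, Mai]. Let $\Sigma$ be a finite set of places of a number field $k$, containing the archimedean ones. Let $\Omega$ be the maximal unramified pro-2 extension of $k$ in which $\Sigma$ splits completely. If $\operatorname{Gal}(\Omega/k)$ needs at least $2+2\sqrt{|\Sigma|+1}$ generators, then it is infinite.

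Choose a set $Q$ of $|T|+2$ odd primes outside $T$, and put $P=T\cup Q$. Choose distinct primes $\ell_1,\dots,\ell_u\equiv1\pmod{8\prod_{p\in P}p}$. Put $k=\mathbb Q(\sqrt{\ell_1\cdots\ell_u})$, and let $\Sigma$ consist of its $2|P|+2$ places above $P\cup\{\infty\}$.

The field $\mathbb Q(\sqrt{\ell_1},\dots,\sqrt{\ell_u})$ is totally real, unramified over $k$, and completely split at $P$. So $\operatorname{Gal}(\Omega/k)$ needs at least $u-1$ generators. Fix $u$ large enough that $\Omega/k$ is infinite. By maximality, $\Omega$ is a Galois pro-2 extension of $\mathbb Q$.

Set $L_0=k$. Given $L_i\subset\Omega$ Galois over $\mathbb Q$, list its unramified quadratic extensions by Proposition 6. Let $L_{i+1}$ be the first that is totally real, Galois over $\mathbb Q$, and completely split at $P$. Any such extension lies in $\Omega$. One exists because $\Omega$ is infinite, by the fact about 2-groups used above. This defines a base tower.

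Take $\mathfrak m=(\prod_{q\in Q}q)$. Since $P$ splits completely in $L_i$,
$$\operatorname{rk}_2(\mathcal O_{L_i}/\mathfrak m)^\times=(|T|+2)d_i,\qquad s(L_i)=(|T|+1)d_i.$$
So (2) holds with $c=1$. Proposition 8 gives an explicit tower of totally real Galois fields that are completely split at $T$. Put $\mathbb Q$ at its bottom.

Only the $\ell_j$ and the primes of $Q$ can ramify. They are odd, so the ramification is tame. Each $\ell_j$ has ramification index 2. A prime of $Q$ is unramified in $L_i$, and its inertia groups in $A_i/L_i$ are cyclic of exponent at most 2. These finitely many ramification indices are bounded and nondecreasing along the tower, so they stabilize. From then on the tower is unramified. ∎

### Proof of Theorem 2

Let $k$ be the given field, and let $e_{\mathfrak p}\in\{1,2,4,\dots,\infty\}$ be the ramification indices of the given extension. The tame discriminant formula gives
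$$\operatorname{rd}(k)\prod_{\mathfrak p}\mathrm N(\mathfrak p)^{(1-1/e_{\mathfrak p})/[k:\mathbb Q]}\le D.$$
Consider the finite Galois 2-extensions of $k$ with ramification index at most $e_{\mathfrak p}$ at every $\mathfrak p$. They all have root discriminant at most $D$. Since tame inertia is cyclic, this class is closed under composita, and its union is infinite. As before, every member has a quadratic extension in the class, which Proposition 6 and (A1) find. We obtain a base tower $(L_i)$, Galois over $k$ and unramified over $k$ at the primes above 2.

For each prime $\mathfrak p\mid2$ of $k$, the number of primes of $L_i$ above $\mathfrak p$ tends to infinity. Otherwise its decomposition group in $\operatorname{Gal}(\bigcup L_i/k)$ would be open. That group is procyclic, so some number field would have an infinite abelian extension that is tame and ramified at only finitely many primes. This is impossible, since such an extension lies in a single ray class field.

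The primes above $\mathfrak p$ have equal norms. So, given $0<\eta<1/2$, we may discard finitely many levels and assume that every prime of $L_0$ above 2 has norm at most $2^{\eta d_0}$. Multiply prime factors of $2\mathcal O_{L_0}$ one at a time until the norm exceeds $2^{d_0/2}$. This gives an ideal $\mathfrak c\mid2$ with
$$\mathrm N(\mathfrak c)=2^{\theta d_0},\qquad \tfrac12<\theta\le\tfrac12+\eta.$$

Take $\mathfrak m=\mathfrak c^2$ and $T=\varnothing$. In $L_i$, the subgroup $(1+\mathfrak c)/(1+\mathfrak c^2)\cong\mathfrak c/\mathfrak c^2$ has order $2^{\theta d_i}$. It has exponent 2 because $2\in\mathfrak c$. Also $s(L_i)=d_i/2$. Thus (2) holds with $c=\theta-\frac12$, and Proposition 8 gives root discriminant at most $4^\theta D\le2\cdot4^\eta D$. Take $\eta$ small.

The totally complex record tower of [HMR] is a tame pro-2 tower satisfying the hypothesis with $D=78.43$, and $2D<157$. ∎

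### Proof of Theorem 3

Use the fields from the proof of Theorem 1, with $T=\varnothing$. Take the least $i$ with $2^{d_i}\ge2+\log_3n$, and write $L=L_i$, $A=A_i$, $d=d_i$. Then $2^{O(d)}=(\log n)^{O(1)}$. There are at least $2^d-1$ and at most $2^{O(d)}$ admissible extensions $E/L$. Hence $A$ has degree $2^{O(d)}$, and we can compute $A$ and $F=A(\zeta_3)$ in time $2^{O(d)}$.

For each admissible $E$ we find a nonzero $\gamma_E\in\mathcal O_E$ such that:

1. the ideal $(\gamma_E)$ is a cube;
2. $\mathrm N_{E/L}(\gamma_E)$ is a cube in $L$;
3. $\gamma_E$ is not a cube in $E$.

The unit groups of $E$ and $L$ modulo cubes have dimensions $2d-1$ and $d-1$ over $\mathbb F_3$. So some unit $u$ has these properties. The box
$$|\sigma z|\le\operatorname{rd}(E)^{1/2}\,|\sigma u|^{-1/3}\qquad(\sigma:E\to\mathbb R)$$
has volume $2^{2d}|\Delta_E|^{1/2}$, so it contains a nonzero $z\in\mathcal O_E$. Then $uz^3$ has the three properties and satisfies $\|uz^3\|_\infty\le\operatorname{rd}(E)^{3/2}=O(1)$. We can therefore find $\gamma_E$ in time $2^{O(d)}$ by testing the short integers of $E$.

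The class of $\gamma_E$ in $A^\times/A^{\times3}$ is nontrivial, because $[A:E]$ is prime to 3. By property 2, $\operatorname{Gal}(A/L)$ acts on this class through the quadratic character of $E$. Eigenvectors for distinct characters are linearly independent. So the $\gamma_E$ are independent modulo cubes in $A$, and also in its quadratic extension $F$.

By Kummer theory, adjoining the cube roots of any $r$ of them multiplies the degree of $F$ by $3^r$. Choose the least $r$ with $3^r[F:\mathbb Q]\ge n$. There are enough elements, since $r\le1+\log_3n\le2^d-1$. For large $n$ we have $[F:\mathbb Q]<n$, so the degree lies in $[n,3n)$.

The field $F$ is Galois over $\mathbb Q$. The normal closure $\widetilde K$ is therefore obtained from $F$ by adjoining cube roots of elements that generate cubes of ideals. At any prime, each cubic subextension of $\widetilde K/F$ is generated by the cube root of a local unit. Its discriminant thus divides 27. By the conductor–discriminant formula, $\mathfrak d_{\widetilde K/F}$ is the product of these $([\widetilde K:F]-1)/2$ discriminants. Hence
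$$\operatorname{rd}(\widetilde K)\le\sqrt{27}\,\operatorname{rd}(F)\le9\operatorname{rd}(A)=O(1).\qquad∎$$

## 5. Explicit almost universal lattices

For a full lattice $\Lambda\subset M_t(\mathbb C)^n$, put
$$\delta(\Lambda)=\operatorname{covol}(\Lambda)^{-1/(2t)}\inf_{0\ne X\in\Lambda}\prod_{j=1}^n|\det X_j|.$$
The main theorems of [LVL] apply to any family in which $\delta(\Lambda)^{2/n}$ and $\delta(\Lambda^*)^{2/n}$ are at least some $\delta_0>0$. On the channels considered there, they give semantic security at all rates below $C_b-C_e-2t\ln(2t/\pi)+2\ln\delta_0$.

**Corollary 9.** For every fixed $t$, such a family can be constructed in deterministic time $n^{O(1)}$. For $t=1$, the gap can be taken to be $2\ln(157/\pi)$.

*Proof.* For $t=1$, the integers of a totally complex field $K$ give $\delta_0=2/\operatorname{rd}(K)$ [LVL, §II]. Apply Theorem 2.

For general $t$, fix a central division algebra $\mathcal D\subset M_t(\mathbb C)$ of degree $t$ over $\mathbb Q(i)$, with Hasse invariants $\pm1/t$ at the two primes above 5. Fix an order $\mathcal R\subset\mathcal D$. Take $K$ of degree $n$ from Theorem 1 with $T=\{5\}$. Since 5 splits completely, $\mathcal D\otimes_{\mathbb Q}K$ still has an invariant $1/t$, so it is a division algebra over $K(i)$.

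The real embeddings of $K$ map $\mathcal R\otimes\mathcal O_K$ to a lattice $\Lambda\subset M_t(\mathbb C)^n$ of covolume $\operatorname{covol}(\mathcal R)^n|\Delta_K|^{t^2}$. This lies between $e^{-O(n)}$ and $e^{O(n)}$. For $X\ne0$, the product $\prod|\det X_j|^2$ is the absolute norm of a nonzero integral reduced norm, so it is at least 1.

The dual lattice is $\mathcal R^*\otimes\mathcal O_K^\vee$, where $\mathcal O_K^\vee$ is the inverse different. The form $\operatorname{Re}\operatorname{tr}(XY)$ is rational and nondegenerate on $\mathcal D$, so $a\mathcal R^*\subseteq\mathcal R^\dagger$ for a fixed positive integer $a$. By tameness, $b\mathcal O_K^\vee\subseteq\mathcal O_K$, where $b$ is the product of the primes ramified in the tower. Hence $\prod|\det X_j|\ge(ab)^{-tn}$ on $\Lambda^*\setminus\{0\}$. ∎

Likewise, the reduction of [PR] with factor $O(\sqrt{\log n})$ now applies to a family of fields that can be computed in polynomial time.

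## 6. Proof of Theorem 4

This section is independent of the preceding ones. Part (a) uses doubly exponential concentration, as in [GCP]. Part (b) combines concatenation, invertible hashing as in [BTV], and the idea of Guruswami and Smith [GuS] of sending the seed of a random code inside the codeword.

Fix $\delta>0$, $R'$ and $0<p<1$ such that
$$R'>C_e+2\delta,\qquad R+R'<C_b-3\delta,\qquad t\ln(1/p)<\delta/2.$$

For a channel density $W$ and a reference output density $Q$, put $\jmath(x,y)=\ln(W(y|x)/Q(y))$. For every $x$, Markov's inequality gives
$$Q\{y:\jmath(x,y)>\tau\}\le e^{-\tau}.\tag{3}$$

We also need the standard soft covering bound. Let $x_1,\dots,x_J$ each have law $P$. Suppose every pair is independent, or every pair is distributed as two draws without replacement from a fixed list. Then
$$\mathbb E\,\mathrm{TV}\Bigl(\frac1J\sum_rW(\cdot|x_r),\,PW\Bigr)\le\Pr_{P,W}[\jmath>\tau]+\sqrt{e^\tau/J}.\tag{4}$$
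To see this, split $W$ according to whether $\jmath>\tau$. That part contributes at most the first term. For the other part, the average at $y$ has variance at most $e^\tau Q(y)\,PW(y)/J$, since the covariances are nonpositive. Integrate the square root and apply Cauchy–Schwarz.

### Part (a)

Replacing $H$ by $(H^*H)^{1/2}$ gives an equivalent channel, and likewise for $G$. So assume both are $tN\times tN$. Bob can add noise to arrange $I(H)=NC_b$. All matrices then have operator norm at most $e^{NC_b/2}$, so the two sets of matrices have $e^{-N}$-nets of size $e^{O(N^3)}$. When $\|x\|^2\le tN$, passing to a net point changes the output law by at most $\sqrt{tN}e^{-N}$ in total variation. It suffices to treat the nets.

Let $P_0$ be the i.i.d. complex Gaussian law of variance $p$, and let $P$ be $P_0$ conditioned on $\|x\|^2\le tN$. For large $N$ we have $P\le2P_0$. Take $Q=P_0W$. Under $P_0$,
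$$\jmath=I(\sqrt pH)+y^*(1+pHH^*)^{-1}y-\|w\|^2.$$
Each of the last two quadratic forms is a sum of $tN$ independent unit exponential variables. Also $0\le I(H)-I(\sqrt pH)<\delta N/2$. Hence, under $P$ and uniformly in $H$,
$$\Pr\bigl[\,|\jmath-I(H)|\ge\delta N\,\bigr]\le e^{-\Omega(N)}.\tag{5}$$

For each of $\lceil e^{NR}\rceil$ messages $\mu$, draw $J=\lceil e^{NR'}\rceil$ independent words $x_{\mu,r}$ from $P$. Alice chooses $r$ uniformly.

*Secrecy.* Fix $G$ and $\mu$. By (4) and (5) with $\tau=N(C_e+\delta)$, the distance from Eve's law to $PW$ has mean $e^{-\Omega(N)}$. Changing one word changes this distance by at most $1/J$. By the bounded differences inequality [Mc], it exceeds its mean by $e^{-NR'/4}$ with probability at most $\exp(-2e^{NR'/2})$.

*Reliability.* Fix $H$, and put $S(x)=\{y:\jmath(x,y)>N(C_b-\delta)\}$. Bob outputs the unique message having a word $x$ with $y\in S(x)$, if there is one. Fix $\mu$ and condition on the words of all other messages. By (3), the union $U$ of their sets has $Q(U)=e^{-\Omega(N)}$. The error for $\mu$ is at most
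$$\frac1J\sum_rW\bigl(U\cup S(x_{\mu,r})^c\mid x_{\mu,r}\bigr).$$
The terms are independent and lie in $[0,1]$. By (5) and $PW\le2Q$, their mean is $e^{-\Omega(N)}$. Hoeffding's inequality gives the same doubly exponential deviation bound.

A union bound over the messages and both nets proves (a).

### Part (b)

Call a quantity *negligible* if it is $e^{-N^{\Omega(1)}}$, uniformly in the channels and the message.

**Alphabet.** Let $M$ be a power of 2 of order $(\ln N)^2$. Divide the real line into $M$ intervals of equal standard Gaussian probability. Represent each by its endpoint nearest zero, rounded symmetrically toward zero to a rational number within $1/M$. The bounded intervals have total length $O(\sqrt{\ln M})$, so the mean square error is $O((\ln M)/M)$.

After scaling, apply this to each real coordinate of $X_0\sim\mathcal{CN}(0,p\,\mathrm{Id}_t)$. The result $X$ is uniform on a list of $e^b$ points, where $b=O(\ln\ln N)$. It has mean zero and covariance $p'\,\mathrm{Id}_t$, with $p'\le p$ and $p'\to p$.

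Suppose first that $\|H_i\|^2\le\ln N$. Let $Y=H_iX+w$, and let $Q_0$ be the output law for input $X_0$. In terms of relative entropy,
$$I(X;Y)=\mathbb E\,D\bigl(W(\cdot|X)\,\|\,Q_0\bigr)-D(P_Y\|Q_0).$$
By the formula for Gaussian relative entropy, the first term is at least $I(\sqrt pH_i)-t(p-p')/p$. By convexity, the second is at most $\mathbb E\|H_i(X-X_0)\|^2=o(1)$. Increasing the singular values can only increase mutual information. For Eve, Gaussian inputs maximize it. Therefore
$$\frac1N\sum_iI(X;H_iX+w)\ge C_b-\delta,\qquad \frac1N\sum_iI(X;G_iX+w')\le C_e.\tag{6}$$

From now on, the reference law at each position is the output law for $X$. The one-letter density satisfies $\jmath\le b$ and $\Pr[\jmath<-z]\le e^{-z}$. Hence $\mathbb E\jmath^2\le b^2+2$.

**Parameters.** Fix $R+R'<R_2<R_1<C_b-3\delta$. For $\ell$ a power of 2, put
$$a=\lceil R_1\ell/\ln2\rceil,\qquad s=2^a,\qquad m=s\ell.$$
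Take the largest $\ell$ with $m\le N^{1/20}$. Then $\ell=\Theta(\ln N)$ and $s=N^{\Omega(1)}$. The Reed–Solomon code over $\mathbb F_s$ of length $s$ and dimension $\kappa=\lceil sR_2/R_1\rceil$ corrects $\gamma s$ errors in polynomial time, for a fixed $\gamma>0$. Identify its set of inputs with $\mathbb F=\mathbb F_{2^{a\kappa}}$.

**Seed.** Alice samples the following independently.

1. An interleaver. Arrange the $N$ positions in $m$ rows, permute the rows uniformly, and give each row an independent uniform cyclic shift. Each column is a *frame*, divided into $s$ blocks of length $\ell$.
2. For each of the $s$ block indices, a codebook of $s$ words of length $\ell$, with independent entries distributed as $X$.
3. Uniform elements $\alpha\in\mathbb F^\times$ and $\beta\in\mathbb F$.

All frames use the same seed. It can be generated from $h=m^3$ uniform bits, up to a negligible error in total variation.

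**Encoding.** Each frame carries $\lceil Rm/\ln2\rceil$ message bits $\mu$. Pad them with fresh uniform bits $r$ to an element $(\mu,r)\in\mathbb F$. There are $J\ge e^{R'm}$ choices of $r$. Encode $u=\alpha\cdot(\mu,r)+\beta$ with the Reed–Solomon code, and encode each resulting symbol with its codebook.

To send the seed, put $q=\sqrt N$ and identify the original positions with $\mathbb F_q^2$. Alice picks a uniform polynomial $f$ of degree less than $2h$ over $\mathbb F_q$. She takes her $h$ seed bits from its top $h$ coefficients. Even given the seed, the values $f(z)$ are uniform and $h$-wise independent. At each position $(z,f(z))$, she replaces the symbol by a *pulse* of amplitude $N^{1/5}$ on an independently and uniformly chosen antenna. The expected energy is at most $ptN+o(N)\le tN$.

**Recovering the seed.** Bob declares a pulse at position $i$ if $\|y_i\|>N^{1/10}(1+\|H_i\|_F)$. Except with negligible probability, the noise at every position has norm at most $N^{1/10}$. (By projecting, he may assume at most $t$ receive antennas.) In that case he makes no false declaration. He also detects every pulse that has $\|H_i\|_F^2\ge C_b/2$ and uses a longest column of $H_i$.

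Each position contributes at most $\min(\|H_i\|_F^2,\,O(\ln\ln N))$ to $I_{\ln N}(H)$. So $\Omega(N/\ln\ln N)$ positions have $\|H_i\|_F^2\ge C_b/2$. The number of pulses of the kind just described is thus a sum of $h$-wise independent indicators, with mean $\nu=\Omega(q/\ln\ln N)$. By [BR], it is below $\nu/2$ with probability at most $8(8h/\nu)^{h/2}$. This is negligible, since $h\le N^{3/20}$. Bob therefore finds at least $2h$ points of the graph of $f$ and interpolates.

**Recovering the message.** Bob decodes each block to the nearest word of its codebook, as seen through the channel. He then decodes the Reed–Solomon code and inverts the affine map. This takes polynomial time.

Fix a frame. Given the seed, it contains at least $v=\lceil\gamma s/2\rceil$ pulses with probability at most $\binom mvq^{-v}$, which is negligible. It remains to show that, without pulses, at most $\gamma s/2$ blocks are wrong.

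A block uses $\ell$ rows sampled without replacement, and an independent uniform position in each. By (6), its density $\jmath$ has mean at least $\ell(C_b-\delta)$. Its variance is at most $\ell(b^2+2)$. Nearest-word decoding succeeds if the true word is the only one with $\jmath>\ell(C_b-2\delta)$. By Chebyshev's inequality and (3), it fails with probability at most
$$\frac{b^2+2}{\delta^2\ell}+s\,e^{-\ell(C_b-2\delta)}=o(1).$$

Given $u$ and the row permutation $\pi$, the blocks of the frame fail independently, with probabilities $p_j(\pi)$. The sum $\sum_jp_j(\pi)$ has mean $o(s)$ and changes by at most 2 under a transposition. By the bounded differences inequality for permutations [Mc], it exceeds $\gamma s/4$ with probability $e^{-\Omega(s^2/m)}$. This is negligible, since $s^2/m=s/\ell$. Hoeffding's inequality and a union bound over frames complete the proof of reliability.

**Secrecy.** Give Eve $f$ and the outputs she would have received without pulses. From these she can simulate her true view. Given the seed and the message, the frames are independent.

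Fix a frame, the interleaver and the codebooks. Over the choice of $\alpha$ and $\beta$, two different pads give a uniform pair of distinct values of $u$. So (4) applies, with $P$ the law of the word encoding a uniform $u$. The law $PW$ does not depend on the message. Take $\tau=m(C_e+\delta)$. The second term of (4) is then at most $e^{-\delta m/2}$.

Average the first term over the codebooks and row shifts. Then $\jmath$ is a sum of $m$ independent variables, each at most $b$ and with second moment at most $b^2+2$. By (6), its mean is at most $mC_e$. The one-sided Bernstein inequality gives $\Pr[\jmath>\tau]\le e^{-\Omega(m/b^2)}$.

Summing over frames and averaging over the seed, Eve's view is negligibly close to a law that does not depend on the message. ∎
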